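\documentclass[letterpaper,11pt]{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage{fullpage}

\newcommand{\eps}{\varepsilon}
\newcommand{\G}{\mathcal{G}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\basic}{\mathsf{BasicGen}}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\indicate}{\mathbf{1}}
\newcommand{\inprod}[1]{\langle #1 \rangle}
\newcommand{\ceil}[1]{\left\lceil #1 \right\rceil}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\title{Fast Derandomization of Sketches in Optimal Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
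We show that the random oracle can be removed from any linear sketch at
the cost of a constant factor in space and a polylogarithmic factor in
update time. The result rests on a pseudorandom generator for sums of
$n$ independent terms, each a function of $r$ random bits, in an
arbitrary abelian group of order at most $2^S$. Its seed length is the
optimal $O(S+r+\log n)$, and its error in total variation is any fixed
inverse polynomial in the seed length. The previous bound, due to
[Gopalan-Kane-Meka, FOCS 2015], was larger by a factor
$\log^2(S+r+\log n)$. The same generator also derandomizes sketches
that keep minima or maxima.
\end{abstract}

\section{Introduction}\label{sec:intro}
Many streaming algorithms are first analyzed with a {\em random oracle},
which gives every coordinate of the input its own independent random
string and takes no memory. Examples include the stable sketches for
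frequency moments \cite{Indyk06,Li08}, the refined analysis of
CountSketch \cite{MP14}, HyperLogLog \cite{FFGM07}, and the sketches
built from L\'evy processes in \cite{PW25}. Indyk \cite{Indyk06} showed
that Nisan's generator \cite{Nisan92} can stand in for the oracle, at the
price of a logarithmic factor in space. Avoiding that factor has since
required a separate argument for each algorithm. For the moments $F_p$
with $0<p<2$, Kane, Nelson, and Woodruff \cite{KNW10} did so by proving
that particular estimators tolerate bounded independence. When Kane,
Nelson, Porat, and Woodruff \cite{KNPW11} needed a different estimator
in order to have fast updates, they had to modify it and give a new
proof. We ask whether there is a single method that keeps the space
optimal and the updates fast for every sketch.

We use the following model. The states of a {\em sketch} form a finite
commutative monoid $(\G,+)$ with $|\G|\le 2^S$. The oracle holds
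independent uniform strings $U_1,\ldots,U_n\in\{0,1\}^r$. An update to
coordinate $i$ adds to the state an element of $\G$ computed from the
update and from $U_i$. The final state is therefore
\begin{equation}\label{eq:sum}
f_1(U_1)+\cdots+f_n(U_n),
\end{equation}
for functions $f_i:\{0,1\}^r\to\G$ determined by the stream. In a linear
sketch of a vector $x$, $\G$ is an abelian group and $f_i(U_i)$ is $x_i$
times the $i$th column. In a sketch that keeps minima, maxima, or
unions, $\G$ is a {\em semilattice}, meaning that $z+z=z$ for all $z$.
Throughout, $\G$ is of one of these two kinds. A distribution of
$(Y_1,\ldots,Y_n)$ is {\em $\delta$-pseudorandom} if, for every such $\G$
and all $f_1,\ldots,f_n$, the sum $\sum_i f_i(Y_i)$ is within total
variation distance $\delta$ of \eqref{eq:sum}. We write
$$s_0=S+r+\log n .$$
Unless $S>nr$, in which case the whole oracle fits in memory, a seed of
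$\Omega(s_0)$ bits is necessary (Remark~\ref{rem:lower}).

\begin{figure}[t]
\begin{center}
\begin{small}
\begin{tabular}{|lll|}
\hline
Paper & Seed length & Which sketches\\ \hline
\cite{Nisan92,Indyk06} & $O(s_0\log n)$ & all\\ \hline
\cite{NZ96} & $O(s_0)$ & all, provided $n\le\poly(s_0)$\\ \hline
\cite{KNW10,KNPW11} & $O(s_0)$ & particular $F_p$ estimators\\ \hline
\cite{GKM15,JW18} & $O(s_0\log^2 s_0)$ & all linear sketches\\ \hline
\cite{KPTW23} & $O(jn^{1/j}s_0)$, any $j\ge1$ & all\\ \hline
this work & $O(s_0)$ & all linear and all semilattice sketches\\ \hline
\end{tabular}
\end{small}
\caption{Ways of removing the oracle, at constant error.}\label{fig:prev}
\end{center}
\end{figure}

\medskip
\noindent\textbf{Our Contribution: }
For every constant $c$ we give an explicit $s_0^{-c}$-pseudorandom
generator with seed length $O(s_0)$. For general $\delta$ the seed length
is
\begin{equation}\label{eq:seed}
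O\left(S+(r+\log n)\ceil{\frac{\log(1/\delta)}{\log s_0}}
+\log^{3/2}(1/\delta)\right)
\end{equation}
(Theorem~\ref{thm:prg}). Any sketch can be run without its oracle within
this much space, and its worst-case update time grows by only a
polylogarithmic factor (Theorem~\ref{thm:stream}). The whole distribution
of the state is preserved, so nothing needs to be known about the
estimator. Some special cases follow.
\begin{itemize}
\item The sketches of \cite{Indyk06,Li08} run in their oracle-model
space with any estimator whatsoever. The optimal space bound for $F_p$
was already known \cite{KNW10}, but it now needs no argument specific to
stable distributions.
\item If $r=O(\log n)$ and $\delta=1/\poly(n)$, the space is
$O(S+\log^2n/\log\log n)$.
\item HyperLogLog with $\eps^{-2}\le n$ registers can be run in
$O(\eps^{-2}\log\log n+\log n)$ bits in total, with essentially its ideal
output distribution.
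\item A seed of $O(\log n)$ bits fools every sum $\sum_i a_iY_i \bmod m$
of bits $Y_i$, for all $m\le\poly(n)$, with error $1/\polylog(n)$ in
total variation. A seed of $O(d\log n)$ bits fools every function of $d$
linear forms with polynomially bounded integer weights.
\end{itemize}
We do not claim an optimal dependence on $\delta$. For $s_0=\Theta(\log n)$
and $\delta=1/\poly(n)$, the generator of \cite{GKM15} is still the better
one. We also leave open the case of an arbitrary commutative monoid.

\subsection{Previous Work}\label{sec:related}
Figure~\ref{fig:prev} lists the known ways of removing the oracle.
Indyk's observation \cite{Indyk06} was that \eqref{eq:sum} can be computed
by reading $U_1,\ldots,U_n$ once, so that any generator for
space-bounded computation applies. The generator of Nisan and Zuckerman
\cite{NZ96} has optimal seed length, but its stretch is only polynomial.
Kacham, Pagh, Thorup, and Woodruff \cite{KPTW23} gave a variant of Nisan's
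generator that trades seed length for evaluation time. With
problem-specific arguments they obtained fast and space-optimal
algorithms in several parameter ranges.

Generators that exploit commutativity were given for modular sums by
Lovett, Reingold, Trevisan, and Vadhan \cite{LRTV09} and by Meka and
Zuckerman \cite{MZ09}. Their seed length is logarithmic for a fixed
modulus but not for a polynomially large one. Gopalan, Meka, Reingold,
and Zuckerman \cite{GMRZ13} achieved logarithmic seed length at constant
error when the $f_i$ are $0/1$-valued and are added as integers. The
closest work to ours is that of Gopalan, Kane, and Meka \cite{GKM15}. They
fool products $\prod_i F_i(U_i)$ of functions into the unit disk with error
$\eta$ and seed length $O(\lambda\log^2\lambda)$, where
$\l@mbda$ is $r+\log(n/\eta)$.
Taking $\eta=\delta2^{-S}$ and summing over characters handles every
abelian group. Jayaram and Woodruff \cite{JW18} used this generator to
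derandomize linear sketches.

\subsection{Overview of our approach}
Fooling every character of $\G$ to within $2^{-S}$ is more than we know
how to do with $O(s_0)$ bits. We avoid it by working in total variation
throughout. We partition $[n]$ into $\poly(s_0)$ {\em classes} and use an
independent $k$-wise independent hash function inside each class, where
$k=O(1)$ at constant error. The sum can be computed by reading the class
seeds one at a time, so \cite{NZ96} lets us generate all of them from
$O(s_0)$ bits. Hashing into classes and recycling their seeds is a
familiar design \cite{GMRZ13,MZ13}. The task is to show that bounded
independence inside the classes fools an arbitrary test on an arbitrary
group.

The FT-mollification method used in \cite{KNW10,KNPW11} first replaces the
test by a band-limited one and then applies Taylor's theorem. An
arbitrary test cannot be smoothed without changing its value. However,
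the coordinates that are still truly random smooth it for us, as in
\cite{AW89,GMRZ13,HLV18}. Our first main step quantifies this in every
group. If $p$ is the law of a sum of independent terms, then most of the
Fourier mass of $\sqrt p$ lies on characters whose total variance over
those terms is $O(S)$. The proof is an entropy argument, in the spirit of
the proof of Chang's lemma in \cite{IMR14}.

Our second main step is to apply Taylor's theorem to the translates of
$\sqrt p$, viewed as vectors in $\ell_2(\G)$. The expectation of a test is
a bounded quadratic form in this vector. Errors for different characters
are thus {\em averaged}, with weights summing to at most one, and no
factor $|\G|$ is lost.

Finally, as in \cite{LRTV09,GKM15}, we sample coordinates at geometrically
decreasing rates, and a nearly independent hash function spreads the
variance of every character over many buckets. Each level is then
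smoothed by the next sparser one. For fast updates we use a locally
computable extractor inside \cite{NZ96}, together with the buffering and
multipoint evaluation of \cite{KNPW11}.

\subsection{Notation}\label{sec:notation}
We write $[n]=\{1,\ldots,n\}$ and $\iota=\sqrt{-1}$. Logarithms are to base
$2$, and $n\ge2$ is a power of $2$ without loss of generality. Space is
counted in bits. A {\em $k$-wise independent} family always has uniform
marginals. A function of $n$ strings has {\em degree} at most $k$ if it is a
sum of functions that each depend on at most $k$ of the strings. Such a
function has the same expectation under every $k$-wise independent
distribution.

We fix $\G$ and $f_1,\ldots,f_n$, and put $X_i=f_i(U_i)$. For
$A\subseteq[n]$ we let $X_A=\sum_{i\in A}X_i$, and $p_A$ is the law of
$X_A$. Convolution on $\G$ is commutative and satisfies
$\|f*g\|_1\le\|f\|_1\|g\|_1$. Norms on functions use the counting measure.
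When $\G$ is a group, we put $(T_av)(x)=v(x-a)$ and
$\hat v(\chi)=|\G|^{-1/2}\sum_xv(x)\chi(x)$. The map $v\mapsto\hat v$ is then
unitary, and $\widehat{T_av}(\chi)=\chi(a)\hat v(\chi)$.

The parameter $s\ge S$ is a power of $2$ larger than a universal
constant, and $k$ is a positive multiple of $4$.

\subsection{Organization}
In Section~\ref{sec:moll} we approximate $p_A$ by a band-limited function.
In Section~\ref{sec:class} we show that convolution with such a function
makes bounded independence sufficient for one class. In
Section~\ref{sec:basic} we construct the classes, and in
Section~\ref{sec:final} we shorten the seed and speed up the updates. Two
auxiliary constructions are in the appendix.

\section{Mollifying with a partial sum}\label{sec:moll}
We begin with two definitions that let us treat groups and semilattices
together.

\begin{definition}
If $\G$ is a group, a {\em frequency} is a character $\chi$ of $\G$, and
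$\sigma_i(\chi)=1-|\E[\chi(X_i)]|^2$. If $\G$ is a semilattice, a frequency
is an element $\chi\in\G$, and $\sigma_i(\chi)=\Pr[X_i+\chi\ne\chi]$. In both
cases $V_A(\chi)=\sum_{i\in A}\sigma_i(\chi)$ and $V=V_{[n]}$.
\end{definition}

There are at most $2^s$ frequencies, and $0\le\sigma_i(\chi)\le1$.

\begin{definition}
Let $\Gamma$ be a set of frequencies. A function $\psi:\G\to[0,\infty)$ is
{\em $\Gamma$-limited} if the following holds. When $\G$ is a group,
$\psi=|v|^2$ for some $v:\G\to\C$ with $\|v\|_2\le1$ and $\hat v$ supported
on $\Gamma$. When $\G$ is a semilattice, $\|\psi\|_1\le1$ and $\psi$ is
supported on $\Gamma$.
\end{definition}

The next lemma uses three standard facts. The squared Hellinger distance
$\|\sqrt p-\sqrt q\|_2^2$ does not increase when $p$ and $q$ are convolved
with a common distribution. It is at most the Kullback--Leibler
divergence, in nats. Also, $\sum_iI(X_i;Z)\le H(Z)$ for any $Z$ when the
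$X_i$ are independent.

\begin{lemma}\label{lem:entropy}
Let $\G$ be a group, $A\subseteq[n]$, and $u=\sqrt{p_A}$. Then
$\sum_\chi|\hat u(\chi)|^2V_A(\chi)\le S$.
\end{lemma}
\begin{proof}
Fix $i\in A$, and let $a,a'$ be independent copies of $X_i$. Let
$q_a=T_ap_{A\setminus\{i\}}$, which is the law of $X_A$ given $X_i=a$. Since
$\E|\chi(a)-\chi(a')|^2=2\sigma_i(\chi)$, Parseval's identity gives
$$\sum_\chi|\hat u(\chi)|^2\sigma_i(\chi)=\tfrac12\,\E\|T_au-T_{a'}u\|_2^2 .$$
We have $T_au=\sqrt{T_ap_A}$, and $T_ap_A$ is $q_a$ convolved with the law
of $X_i$. The right side is therefore at most
$$\tfrac12\,\E\|\sqrt{q_a}-\sqrt{q_{a'}}\|_2^2\le
\E\|\sqrt{q_a}-\sqrt{p_A}\|_2^2\le \E[\mathrm{KL}(q_a\,\|\,p_A)]=I(X_i;X_A).$$
The first inequality holds because its left side is the variance of
$\sqrt{q_a}$, which is at most the mean squared distance to any fixed
vector. Summing over $i\in A$ gives at most $H(X_A)\le S$.
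\end{proof}

\begin{theorem}\label{thm:moll}
For $A\subseteq[n]$ let $\Gamma_A=\{\chi:V_A(\chi)\le16s\}$. There is a
$\Gamma_A$-limited function $\psi$ with $\|p_A-\psi\|_1\le1/2$.
\end{theorem}
\begin{proof}
Suppose $\G$ is a group. Let $u=\sqrt{p_A}$, and obtain $v$ from $u$ by
erasing the Fourier coefficients outside $\Gamma_A$. By
Lemma~\ref{lem:entropy}, $\|u-v\|_2^2\le S/(16s)\le1/16$. By Cauchy--Schwarz,
$$\left\|u^2-|v|^2\right\|_1\le\|u-v\|_2\,(\|u\|_2+\|v\|_2)\le1/2 .$$

Suppose $\G$ is a semilattice. If $X_A=\chi$, then $X_i+\chi=\chi$ for every
$i\in A$. Hence $p_A(\chi)\le\prod_{i\in A}(1-\sigma_i(\chi))\le e^{-V_A(\chi)}$.
We let $\psi$ be the restriction of $p_A$ to $\Gamma_A$, which discards mass
at most $2^se^{-16s}$.
\end{proof}

\section{Replacing the contribution from one class}\label{sec:class}
In this section $a=k/4$. We call a random set $A\subseteq[n]$ a
{\em $(k,q)$-sample} if the events $i\in A$ are $k$-wise independent and
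each has probability $q$.

We need one elementary inequality. For integers $N\ge a\ge j$ we have
$\binom Nj\le\binom Nj\binom{N-j}{a-j}=\binom Na\binom aj$. Thus, for $N\ge a$,
\begin{equation}\label{eq:binom}
1+\sum_{j<a}2^j\binom Nj\le1+(3^a-2^a)\binom Na\le3^a\binom Na .
\end{equation}

The following lemma approximates a single character by a function of low
degree. Its proof separates small phases from rare large ones, as is done
in \cite{GKM15}.

\begin{lemma}\label{lem:taylor}
There is a universal constant $C$ such that the following holds. Let $\G$
be a group, $\chi$ a character, and $0<\tau\le1/(Ck)$. For every
$J\subseteq[n]$ there are a function $Q_{\chi,J}$ of degree at most $2a$ and
a number $\eta_\chi(J)$ such that:
\begin{enumerate}
\item $\E\left|\chi\left(\sum_{i\in J}f_i(Y_i)\right)-Q_{\chi,J}(Y)\right|^2
\le\eta_\chi(J)$ for every $k$-wise independent $Y$.
\item $\eta_\chi(J)\le\eta_\chi(A)$ whenever $J\subseteq A$.
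\item $\E_A[\eta_\chi(A)]\le(Ck\tau)^{2a}$ if $A$ is a $(k,q)$-sample and
$qV(\chi)\le\tau^4$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $\zeta_i$ of modulus $1$ with $\E[\chi(X_i)]=\zeta_i|\E[\chi(X_i)]|$.
Write $\chi(f_i(Y_i))=\zeta_ie^{\iota\theta_i}$, where $\theta_i\in(-\pi,\pi]$ is
a function of $Y_i$. Since $|\theta|\le(\pi/2)|e^{\iota\theta}-1|$ on this
interval,
$$\E[\theta_i^2]\le\frac{\pi^2}4\cdot2\,(1-|\E[\chi(X_i)]|)\le5\sigma_i(\chi).$$
Call $i$ {\em large} if $|\theta_i|>\tau$. Define
$$\xi_i=\theta_i\indicate_{|\theta_i|\le\tau}-\E[\theta_i\indicate_{|\theta_i|\le\tau}],
\qquad d_i=(e^{\iota\theta_i}-1)\indicate_{|\theta_i|>\tau}.$$
Let $\Xi=\sum_{i\in J}\xi_i$, and let $N$ be the number of large $i\in J$. For
a constant $\zeta$ of modulus $1$,
$$\chi\Big(\sum_{i\in J}f_i(Y_i)\Big)=\zeta\cdot e^{\iota\Xi}\cdot\prod_{i\in J}(1+d_i).$$
We truncate both factors and set
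$$Q_{\chi,J}=\zeta\cdot\Big(\sum_{j<a}\frac{(\iota\Xi)^j}{j!}\Big)\cdot
\Big(\sum_{I\subseteq J,\ |I|<a}\ \prod_{i\in I}d_i\Big).$$
The first truncation has error at most $\alpha=|\Xi|^a$. The second is exact
when $N<a$, and by \eqref{eq:binom} its error is always at most
$\beta=3^a\binom Na$. Both untruncated factors have modulus $1$, so the
squared error of $Q_{\chi,J}$ is at most
$$(\alpha+\beta+\alpha\beta)^2\le3(\alpha^2+\alpha^4+\beta^2+\beta^4).$$
The right side has degree at most $4a=k$. We let $\eta_\chi(J)$ be its
expectation under full independence, which proves (1).

Enlarging $J$ can only increase $N$. It also adds independent terms of mean
zero to $\Xi$, which can only increase even moments by Jensen's inequality.
This proves (2).

For (3), note that $\eta_\chi(A)$ is a polynomial of degree at most $k$ in
the indicators $I_i=\indicate_{i\in A}$. We may therefore take them to be
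fully independent. Then $\Xi=\sum_iI_i\xi_i$ is a sum of independent terms
of mean zero, each bounded by $2\tau$, with total variance at most $5\tau^4$.
For $j\ge2$ this gives
$\sum_i\E|I_i\xi_i|^j\le5\tau^4(2\tau)^{j-2}\le(3\tau)^j$. Expand $\Xi^m$ for
$m\in\{2a,4a\}$, and group the terms by the partition of $[m]$ that records
which indices coincide. There are at most $m^m$ partitions, and those with
a singleton contribute zero. Hence
$$\E[\Xi^m]\le(3m\tau)^m\le(3k\tau)^{2a}.$$
Next, $N$ is a sum of independent indicators with
$\E[N]\le5\tau^4/\tau^2=5\tau^2\le1$, so $\E\binom Nj\le(5\tau^2)^j/j!$.
Counting quadruples of $a$-sets of large indices by their union,
$$\E\left[\binom Na^4\right]\le\sum_{j=a}^{4a}\binom ja^4\,\E\binom Nj
\le2\cdot2^{16a}(5\tau^2)^a .$$
As $\beta^2\le\beta^4$, (3) follows for $C$ sufficiently large.
\end{proof}

For $J\subseteq[n]$, let $p'_J$ be the law of $\sum_{i\in J}f_i(Y_i)$, where
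$Y$ is drawn from a fixed $k$-wise independent family.

\begin{theorem}\label{thm:class}
Let $\psi$ be $\Gamma$-limited and $0<\tau\le1/(Ck)$. Let $A$ be a
$(k,q)$-sample, and suppose $qV(\chi)\le\tau^4$ for all $\chi\in\Gamma$. Then
$$\E_A\Big[\max_{J\subseteq A}\|(p_J-p'_J)*\psi\|_1\Big]\le6(Ck\tau)^{k/4}.$$
\end{theorem}
\begin{proof}
First suppose $\G$ is a group and $\psi=|v|^2$. Fix $J\subseteq A$ and a test
$\varphi:\G\to[-1,1]$. Let $Y$ be any $k$-wise independent family, and let
$W=\sum_{i\in J}f_i(Y_i)$. The inner product of $\varphi$ with the convolution
of $\psi$ and the law of $W$ equals $\E\inprod{T_Wv,\varphi\cdot T_Wv}$.

Let $Q=Q(Y)\in\ell_2(\G)$ be the vector with
$\hat Q(\chi)=Q_{\chi,J}(Y)\hat v(\chi)$, and let $\Delta=\|T_Wv-Q\|_2$. By
Parseval's identity and Lemma~\ref{lem:taylor},
$$\E[\Delta^2]\le\eta(A):=\sum_{\chi\in\Gamma}|\hat v(\chi)|^2\eta_\chi(A).$$
Multiplication by $\varphi$ has operator norm at most $1$, so
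$$|\inprod{T_Wv,\varphi\cdot T_Wv}-\inprod{Q,\varphi\cdot Q}|
\le\Delta(\|T_Wv\|_2+\|Q\|_2)\le2\Delta+\Delta^2 .$$
The function $\inprod{Q,\varphi\cdot Q}$ has degree at most $4a=k$, so its
expectation is the same for the uniform distribution and for our family.
Maximizing over $\varphi$,
$$\|(p_J-p'_J)*\psi\|_1\le4\sqrt{\eta(A)}+2\eta(A).$$
Since $\|v\|_2\le1$, we have $\E_A[\eta(A)]\le(Ck\tau)^{2a}\le1$. The claim
follows from Jensen's inequality.

Now suppose $\G$ is a semilattice. Fix $\chi\in\Gamma$ and
$\varphi:\G\to[-1,1]$. For $I\subseteq J$ put
$$F(I)=\varphi\Big(\chi+\sum_{i\in I}f_i(Y_i)\Big),\qquad
F^*(I)=\sum_{I'\subseteq I}(-1)^{|I\setminus I'|}F(I'),$$
so that $F(J)=\sum_{I\subseteq J}F^*(I)$ and $|F^*(I)|\le2^{|I|}$. Call $i$
{\em active} if $f_i(Y_i)+\chi\ne\chi$, and let $N$ count the active
$i\in A$. The term $F^*(I)$ vanishes unless all of $I$ is active. By
\eqref{eq:binom}, $F(J)$ therefore differs from $\sum_{|I|<a}F^*(I)$ by at
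most $3^a\binom Na$. Both the truncated sum and this error bound have degree
at most $k$. Hence the laws of $\chi+W$ under the two distributions are at
$\ell_1$ distance at most $2\cdot3^a\,\E\binom Na$, whatever $J$ is. The
expectation of this bound over $A$ is at most $2(3\tau^4)^a$. Averaging over
$\chi$ with weights $\psi(\chi)$ finishes the proof.
\end{proof}

\section{Constructing the classes}\label{sec:basic}
Throughout this section we assume
\begin{equation}\label{eq:params}
S\le s\qquad\text{and}\qquad k(r+\log n+\log s)\le s .
\end{equation}
We put $\nu=\log n$, $B=s^3$, $D=s^{18}$, and $\kappa=\ceil{3s/\log s}$.

\subsection{The $\basic$ generator}
The generator $\basic$ makes the following independent choices.
\begin{enumerate}
\item A function $g:[n]\to[B]$ whose values at any set of at most $2\kappa$
points are within total variation distance $2^{-4s}$ of uniform. We call
$g(i)$ the {\em bucket} of $i$.
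\item For each bucket $b$ and each $e\in\{0,1\}$, a $k$-wise independent
function $h_{b,e}:[n]\to\{0,1\}^\nu\times[D]$.
\item For each $(b,\ell,c)\in[B]\times\{0,\ldots,\nu\}\times[D]$, a $k$-wise
independent function $y_{b,\ell,c}:[n]\to\{0,1\}^r$.
\end{enumerate}
For $0\le\ell\le\nu$ and $c\in[D]$, let
$$A_{\ell,c}=\{i:\ h_{g(i),\,\ell\bmod2}(i)=(z,c)\text{ for some $z$ that
begins with $\ell$ zeros}\}.$$
The {\em level} $\ell(i)$ is the largest $\ell$ such that $i\in A_{\ell,c}$ for
some $c$. That $c$ is unique, and we call it $c(i)$. The level is well
defined because the sets $A_{0,c}$ cover $[n]$. The output of $\basic$ is
$$Y_i=y_{g(i),\ell(i),c(i)}(i).$$
The {\em class} $J_{b,\ell,c}$ is the set of $i$ with
$(g(i),\ell(i),c(i))=(b,\ell,c)$. Note that $J_{b,\ell,c}\subseteq A_{\ell,c}$.
Consecutive levels use different hash functions, so that the sets that
smooth level $\ell$ are independent of the sets $A_{\ell,c}$ given $g$.

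We implement each $h_{b,e}$ as a random polynomial of degree less than $k$
over $\F_{2^w}$, and each $y_{b,\ell,c}$ as $\ceil{r/w}$ such polynomials. Here
$w$ is the least integer of the form $2\cdot3^j$ with $w\ge\nu+\log D$, for
which the field has an explicit representation. By \eqref{eq:params}, each
of these functions has a seed of $O(s)$ bits. Together they use at most
$s^{24}$ bits.

\subsection{A useful event}
For $1\le\ell\le\nu$ and $t\in[s]$, let $A^t_\ell$ be the union of the
$A_{\ell,c}$ over all $c\equiv t\pmod s$. For fixed $\ell$ these $s$ sets are
disjoint, and all their elements have level at least $\ell$. Given $g$, each
of them is a $(k,2^{-\ell}/s)$-sample.

\medskip
\noindent\textbf{Event $\mathcal{E}_\ell$}. For every $t\in[s]$ and every
frequency $\chi$ with $V(\chi)>2^\ell\cdot64s^5$, we have
$V_{A_\ell^t}(\chi)>16s$.
\medskip

This event is determined by $g$ and the functions $h_{b,\,\ell\bmod2}$.

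\begin{lemma}\label{lem:spread}
Fix $\chi$ with $V(\chi)\ge B$. Call a bucket $b$ {\em heavy} if
$V_{g^{-1}(b)}(\chi)\ge V(\chi)/(2B)$. With probability at least
$1-2\cdot2^{-3s}$ there are at least $\kappa$ heavy buckets.
\end{lemma}
\begin{proof}
Draw $2\kappa$ indices independently of each other and of $g$, choosing $i$
with probability $\sigma_i(\chi)/V(\chi)\le1/B$. Let $\mathcal{F}$ be the event
that they occupy at most $\kappa$ buckets. The heavy buckets always carry at
least half of $V(\chi)$. So for any $g$ with fewer than $\kappa$ heavy
buckets, $\mathcal{F}$ has conditional probability at least $4^{-\kappa}$.

Suppose $g$ were fully random. Given the earlier draws and their buckets,
a draw repeats an earlier index with probability at most $2\kappa/B$.
Otherwise it falls in an occupied bucket with probability at most
$2\kappa/B$. The event $\mathcal{F}$ requires at least $\kappa$ draws to fall in
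occupied buckets, so its probability would be at most
$4^\kappa(4\kappa/B)^\kappa$. For the actual $g$ we add $2^{-4s}$. The
probability of having fewer than $\kappa$ heavy buckets is thus at most
$$(64\kappa/B)^\kappa+4^\kappa2^{-4s}\le s^{-\kappa}+2^{-3s}\le2\cdot2^{-3s}.\qedhere$$
\end{proof}

\begin{lemma}\label{lem:event}
$\Pr[\mathcal{E}_\ell]\ge1-2^{-s}$.
\end{lemma}
\begin{proof}
Fix $t$ and $\chi$ with $V(\chi)>2^\ell\cdot64s^5$, and condition on a $g$ that
has at least $\kappa$ heavy buckets. The contribution of a heavy bucket to
$V_{A_\ell^t}(\chi)$ has mean
$$\mu\ge\frac{2^{-\ell}}s\cdot\frac{V(\chi)}{2s^3}>32s .$$
Its variance is at most $\mu$, by pairwise independence and because
$\sigma_i\le1$. By Chebyshev's inequality it is at most $16s$ with probability
at most $4/\mu\le1/s$. Different buckets use independent hash functions, so
this happens for all heavy buckets with probability at most
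$s^{-\kappa}\le2^{-3s}$. By Lemma~\ref{lem:spread} and a union bound over $t$
and $\chi$, the event fails with probability at most
$3\cdot2^{-3s}\cdot s2^s\le2^{-s}$.
\end{proof}

\begin{theorem}\label{thm:basic}
$\basic$ is $(s^{23-k/2}+2^{-s/2})$-pseudorandom.
\end{theorem}
\begin{proof}
For fixed $g$ and $h$, let $P_\ell$ and $P'_\ell$ be the convolutions of $p_J$
and of $p'_J$, respectively, over the $BD$ classes $J$ of level $\ell$. The law
of \eqref{eq:sum} is $P_0*\cdots*P_\nu$, and the conditional law under $\basic$
is $P'_0*\cdots*P'_\nu$. We replace the levels in the order $0,1,\ldots,\nu$. The
$\ell_1$ distance between the two laws is then at most $\sum_\ell\Delta_\ell$,
where
$$\Delta_\ell=\|(P_\ell-P'_\ell)*P_{\ell+1}*\cdots*P_\nu\|_1\le2 .$$
It suffices to bound $\E[\Delta_\ell]$ over the choice of $g$ and $h$.

Fix $\ell<\nu$. Condition on $g$ and the functions $h_{b,\,(\ell+1)\bmod2}$, and
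suppose $\mathcal{E}_{\ell+1}$ holds. For $t\in[s]$ let $p_t$ be the law of the
sum over $A^t_{\ell+1}$. These sets are disjoint and contain only coordinates
of level greater than $\ell$. Hence $p_1*\cdots*p_s$ is a convolution factor of
$P_{\ell+1}*\cdots*P_\nu$.

By Theorem~\ref{thm:moll} and $\mathcal{E}_{\ell+1}$, we can write
$p_t=\psi_t+e_t$, where $\|e_t\|_1\le1/2$ and $\psi_t$ is $\Gamma$-limited for
$$\Gamma=\{\chi:V(\chi)\le2^{\ell}\cdot128s^5\}.$$
The $\psi_t$ are fixed by the conditioning. We have
$$p_1*\cdots*p_s=e_1*\cdots*e_s+\sum_{t=1}^se_1*\cdots*e_{t-1}*\psi_t*p_{t+1}*\cdots*p_s .$$
Using this identity, and then replacing the classes of level $\ell$ one at a
time,
\begin{equation}\label{eq:level}
\Delta_\ell\le2\cdot2^{-s}+\sum_{t=1}^s2^{-(t-1)}\sum_{b,c}
\|(p_{J_{b,\ell,c}}-p'_{J_{b,\ell,c}})*\psi_t\|_1 .
\end{equation}
The functions $h_{b,\,\ell\bmod2}$ are still random, so $A_{\ell,c}$ is a
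$(k,q)$-sample with $q=2^{-\ell}/D$. It contains $J_{b,\ell,c}$. For
$\chi\in\Gamma$ we have $qV(\chi)\le128s^{-13}\le\tau^4$, where $\tau=4s^{-13/4}$.
Since $k\le s$ and $s$ is large, $Ck\tau\le s^{-2}$. By Theorem~\ref{thm:class},
each norm in \eqref{eq:level} has expectation at most $6s^{-k/2}$. Adding the
contribution of the case that $\mathcal{E}_{\ell+1}$ fails
(Lemma~\ref{lem:event}),
$$\E[\Delta_\ell]\le4\cdot2^{-s}+12s^{21-k/2}.$$

The same bound holds for $\ell=\nu$, where no smoothing is needed. Indeed,
$q=1/(nD)$ there, so $qV(\chi)\le1/D\le\tau^4$ for every frequency. We can
therefore apply Theorem~\ref{thm:class} with $\Gamma$ the set of all
frequencies and $\psi$ the point mass at the identity.

There are $\nu+1\le s$ levels. The total variation distance is thus at most
$2s2^{-s}+6s^{22-k/2}$, which is at most the claimed bound.
\end{proof}

\section{The final algorithm: putting it all together}\label{sec:final}
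It remains to shorten the seed of $\basic$. We say a generator
{\em $\delta$-fools} a read-once branching program if it changes the law of
the program's final state by at most $\delta$ in total variation.

\begin{theorem}[Nisan and Zuckerman \cite{NZ96}]\label{thm:nz}
For every constant $c$ and all large $s$, there is a generator that
stretches $O(s)$ bits to $s^c$ bits and $2^{-s^{2/3}}$-fools every read-once
branching program of width $2^{cs}$. It runs in time $\poly(s)$ and space
$O(s)$.
\end{theorem}

\begin{theorem}\label{thm:prg}
For all $n,r,S$ and $0<\delta<1/2$ there is a $\delta$-pseudorandom generator
whose seed length $\sigma$ is bounded by \eqref{eq:seed}. Each $Y_i$ can be
computed from the seed in space $O(\sigma)$ and time $\poly(\sigma)$. In
particular, $\sigma=O(S+r+\log n)$ when $\delta\ge s_0^{-O(1)}$.
\end{theorem}
\begin{proof}
Let $s$ be the least power of $2$ exceeding a large constant multiple of the
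expression in \eqref{eq:seed}. Let $k$ be the least multiple of $4$ with
$k\ge48+2\log(1/\delta)/\log s$. Then \eqref{eq:params} holds. By
Theorem~\ref{thm:basic}, $\basic$ has error at most
$\delta/s+2^{-s/2}\le\delta/2$.

We take the table of $g$ to be a $2^{-14s}$-biased string \cite{NN93,AGHP92}.
Any $2\kappa$ values of $g$ consist of at most $19s$ bits, so by the XOR lemma
they are within $2^{19s/2-14s}\le2^{-4s}$ of uniform. In the powering
construction of \cite{AGHP92}, the seed has $O(s)$ bits, and each value is
computed in space $O(s)$ and time $\poly(s)$.

Now fix $g$. List the remaining random bits of $\basic$ bucket by bucket,
with the seeds of $h_{b,0}$ and $h_{b,1}$ first and the seeds of the
$y_{b,\ell,c}$ after them. A read-once branching program computes
$\sum_if_i(Y_i)$ from this list as follows. While reading bucket $b$, it
remembers the running sum and the seeds of $h_{b,0}$ and $h_{b,1}$. These
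seeds determine all the classes in the bucket. After reading the seed of
$y_{b,\ell,c}$, it adds the contribution of $J_{b,\ell,c}$ and forgets that
seed. The width is $2^{O(s)}$ and the length is at most $s^{24}$.

We produce the list with the generator of Theorem~\ref{thm:nz}, independently
of $g$. This adds error at most $2^{-s^{2/3}}\le\delta/2$. Computing $Y_i$
requires $g(i)$ and three seeds from the list.
\end{proof}

\begin{remark}\label{rem:lower}
\textup{Every generator with error less than $1/2$ has seed length
$\sigma=\Omega(\min\{S,nr\}+r+\log n)$. If $\sigma\le\min\{S,nr\}-1$, record
$\min\{S,nr\}$ of the output bits in a power of $\Z_2$. If $\sigma\le r-1$, let
$f_1$ be the indicator, in $\Z_2$, of the values that $Y_1$ can take, and let
the other $f_i$ be zero. If $2^\sigma<n$, linear algebra gives a nonempty
parity of the first bits of the $Y_i$ that vanishes for every seed. In each
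case the error is at least $1/2$.}
\end{remark}

Time $\poly(s)$ per update is too slow for a large, sparse sketch. We
therefore replace the two slow components. The following theorems are
proved in Appendices~\ref{sec:batch} and~\ref{sec:local}.

\begin{theorem}\label{thm:batch}
There is a distribution of $g$, as required by $\basic$, such that $g$ is
stored in $O(s)$ bits and is sampled in space $O(s)$ and expected time
$\poly(s)$. For $b\le s$, its values at any $b$ points can be computed in time
$s\cdot\polylog(ns)$ with $b\cdot\polylog(ns)$ bits of workspace. For $b=1$,
$O(s)$ bits of workspace suffice.
\end{theorem}

\begin{theorem}\label{thm:local}
For every constant $c$ and all large $s\ge\log^5(1/\delta)$, there is a
generator that stretches $O(s)$ bits to $s^c$ bits and $\delta$-fools every
read-once branching program of width $2^{cs}$. Any one output bit can be
computed in time $\polylog(s/\delta)$ and space $O(s)$.
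\end{theorem}

In the final theorem, the space $S$ of a sketch includes its workspace and
any seeds that it stores itself. Updates are encoded in $O(\log(nM))$ bits,
and reading a bit of the oracle takes one step.

\begin{theorem}\label{thm:stream}
Consider a sketch over an abelian group or a semilattice, with space $S$
and update time $t_u$. Suppose its answer to a query depends only on its
memory and on at most $S/r$ oracle strings, at positions specified by the
query. For every $0<\delta<1/2$ there is a streaming algorithm with no oracle
whose answer, on each stream and query, is within total variation distance
$\delta$ of the answer of the sketch. Its space is bounded by \eqref{eq:seed},
and is $O(S+r+\log n)$ when $\delta\ge s_0^{-O(1)}$. Its worst-case update time
is $t_u\cdot\polylog(nMs_0/\delta)$.
\end{theorem}
\begin{proof}
Condition on the seeds stored by the sketch. For the analysis only, enlarge
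$\G$ by at most $S$ bits that record the oracle strings read by the query.
These bits are combined by XOR if $\G$ is a group, and by OR if it is a
semilattice. The answer is now a function of a sum \eqref{eq:sum} in a monoid
of the same kind and of size at most $2^{2S}$.

We use the generator from the proof of Theorem~\ref{thm:prg}, with $2S$ in
place of $S$, and make two changes. We draw $g$ from Theorem~\ref{thm:batch}.
Also, if $s\ge\log^5(2/\delta)$, we replace Theorem~\ref{thm:nz} by
Theorem~\ref{thm:local} with error $\delta/2$. The error analysis is unchanged.

Let $L=\log(nMs/\delta)$. Any bit of the list of seeds can now be computed in
time $\poly(L)$. This is also true when $s<\log^5(2/\delta)$, since then
$\poly(s)\le\poly(L)$. Given $g(i)$, a bit of $Y_i$ is obtained by evaluating
three polynomials of degree less than $k=O(L)$ over $\F_{2^w}$, where $w=O(L)$.
This takes time $\poly(L)$.

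To evaluate $g$ we buffer updates, as in \cite{KNPW11}. Let
$b=\lfloor s/L^{c'}\rfloor$ for a large constant $c'$. If $b\le1$, then
$s\le\poly(L)$ and we evaluate $g$ directly. Otherwise we keep two buffers of
$b$ updates each. While one fills, we evaluate $g$ on the indices in the
other and then apply those updates to the state. By Theorem~\ref{thm:batch}
this takes time $bt_u\cdot\poly(L)$ and space $O(s)$, and we spread the work
evenly over the $b$ arrivals. A query first empties both buffers.
\end{proof}

If each column of a sketch consists of $d$ independent parts, for instance
one for each row, we may treat the parts as $dn$ separate coordinates. This
typically makes $r$ logarithmic.

\appendix
\section{Appendix}
\subsection{A bucket hash with fast batch evaluation}\label{sec:batch}
The construction is a variant of the small-bias spaces of \cite{AGHP92},
based on the parity checks of Goppa codes. We use the fact that a
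polynomial of degree less than $b$ over a field can be evaluated at $b$
points with $b\cdot\polylog(b)$ field operations \cite[Ch.~10]{GG99}.

\begin{proof}[Proof of Theorem~\ref{thm:batch}]
Let $\F=\F_{2^w}$, identify $[n]$ with a subset of $\F$, and put
$d=\max\{2,\ceil{15s/w}\}$. Choose a uniformly random monic irreducible
$v\in\F[z]$ of degree $d$, and a uniformly random $u\in\F[z]$ of degree less
than $d$. Let $g(i)$ be the first $\log B$ bits of $u(i)/v(i)$. The description
has $O(s)$ bits. We sample $v$ by rejection, using a standard irreducibility
test \cite[Ch.~14]{GG99} that stores $O(1)$ polynomials of degree $O(d)$.

Fix a set $I$ of at most $2\kappa\le s$ points. A nonempty parity of the bits
of $(g(i))_{i\in I}$ equals $\mathrm{Tr}\big(\sum_{i\in I}\lambda_iu(i)/v(i)\big)$
for some $\lambda_i\in\F$ that are not all zero. For fixed $v$, this is
unbiased unless $\sum_i\lambda_iu(i)/v(i)=0$ for every $u$ of degree less than
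$d$. Suppose that is the case, and let $\alpha$ be a root of $v$. By linearity
the identity also holds for $u(z)=v(z)/(z-\alpha)$, which gives
$\sum_i\lambda_i/(i-\alpha)=0$. Thus $v$ divides the nonzero polynomial
$\sum_i\lambda_i\prod_{i'\ne i}(z-i')$, whose degree is less than $s$. At most
$s/d$ of the at least $|\F|^d/(2d)$ choices of $v$ do so. The bias is therefore
at most $2s\cdot2^{-15s}\le2^{-14s}$. The XOR lemma now applies as in the proof
of Theorem~\ref{thm:prg}.

To evaluate $u$ at $b$ points, write $u(z)=\sum_jz^{jb}u_j(z)$ with
$\deg u_j<b$. Evaluate the $u_j$ one at a time by multipoint evaluation, and
combine the values by Horner's rule. Do the same for $v$. This takes
$(d+b)\cdot\polylog(b)$ field operations and stores $b\cdot\polylog(b)$ field
elements. For $b=1$ it stores $O(1)$ field elements.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}\label{sec:local}
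We run the construction of \cite{NZ96} with Trevisan's extractor
\cite{Trevisan01}, which we make local by using the XOR code as in
\cite{DV10}. We include the proof because we need specific parameters.

Let $N=\Theta(s)$ be a power of $2$ with $N\ge8(c+4)s$. Let $q$ be a power of
$2$ in $(s^{1/4}/2,s^{1/4}]$. Put $t=\ceil{c'\log(s/\delta)}$ for a large constant
$c'$, and $u=t\log N$. Since $\log(1/\delta)\le s^{1/5}$ and $s$ is large, we have
$u\le q$.

For $X\in\{0,1\}^N$, view a string $z\in\{0,1\}^u$ as a list of $t$ positions, and
let $E(X,z)$ be the XOR of the bits of $X$ at those positions. Let
$I_1,\ldots,I_{q^3}\subseteq\F_q^2$ be the graphs of the polynomials of degree at
most $2$, restricted to $u$ fixed points of $\F_q$. Any two of these sets share
at most two elements. For $y\in\{0,1\}^{\F_q^2}$, let $\Ext(X,y)$ be the string of
the $q^3$ bits $E(X,y|_{I_j})$.

\begin{lemma}\label{lem:ext}
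Let $X$ be uniform, let $Z$ take at most $2^{N/8}$ values, and let $y$ be
uniform and independent of $(X,Z)$. Then $(Z,\Ext(X,y))$ is within total
variation distance
$$\eta=q^3\left(2^{-N/4}+\sqrt{2^{1-N/5}+0.9^t}\right)$$
of $(Z,U)$, where $U$ is uniform and independent of $Z$.
\end{lemma}
\begin{proof}
By a hybrid argument, it suffices to show that the $j$th bit has average
bias at most $\eta/q^3$ given $Z$, $y$, and the earlier bits. Fix $y$ outside
$I_j$. Each earlier bit is then a function of $X$ and at most two bits of
$z=y|_{I_j}$, so it is described by a table of four bits that depends only
on $X$. Let $Z'$ consist of $Z$ and these tables. Then $Z'$ is independent of
$z$ and takes at most $2^{N/4}$ values. Except with probability $2^{-N/4}$ over
$Z'$, every value of $X$ has conditional probability at most $2^{-N/2}$.

Condition on such a value of $Z'$. Let $X'$ be an independent copy of $X$, and
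let $\rho$ be the fraction of positions where $X$ and $X'$ differ. Then
$$\E_z\Big[\big(\E_X(-1)^{E(X,z)}\big)^2\Big]=\E[(1-2\rho)^t].$$
For each $X$, at most $2\cdot2^{0.29N}$ strings $X'$ have $|1-2\rho|>0.9$. The right
side is thus at most $2^{1-N/5}+0.9^t$, and Cauchy--Schwarz finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $G_0$ output $q^2$ uniform bits. To obtain $G_{j+1}$, cut the output of $G_j$
into blocks $y_1,y_2,\ldots$ of $q^2$ bits. Then output
$\Ext(X,y_1),\Ext(X,y_2),\ldots$ for one fresh uniform $X\in\{0,1\}^N$. Each step
multiplies the length by $q$, so $R=O(c)$ steps give $s^c$ bits from a seed of
$O(s)$ bits.

Consider a program of width at most $2^{N/8}$ that reads
$\Ext(X,y_1),\Ext(X,y_2),\ldots$, where the $y_i$ are uniform and independent.
Apply Lemma~\ref{lem:ext} with $Z$ the state before each block. It shows that
each block adds at most $\eta$ to the distance between the law of the state
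and its law on uniform input. For fixed $X$, the same computation is a
read-once program in the $y_i$, whose width is larger by a factor of at most
$2^{q^2}$. We may therefore repeat the argument for $G_j$. All the widths that
arise are at most $2^{cs+Rq^2}\le2^{N/8}$. The total error is at most
$\poly(s)\cdot\eta$, which is at most $\delta$ when $c'$ is large.

One bit of $G_{j+1}$ is computed from $u$ bits of $G_j$ and $t$ bits of $X$. One
output bit thus takes time $u^R\cdot\polylog(s)=\polylog(s/\delta)$, and the
recursion uses $O(s)$ bits of space.
\end{proof}

\end{document}
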